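\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{enumitem}
\usepackage[DIV=12]{typearea}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Higher spin rows and the surface tension of the six vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
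We prove that the surface tension of the six vertex model is strictly convex for all positive weights with $\Delta<1$. This was known for $c\ge\max(a,b)$, where the height function satisfies the FKG inequality. It follows that the free energy is continuously differentiable in the external fields, that every interior slope is carried by an ergodic Gibbs measure, and that the height function has a limit shape in general domains. By the Yang-Baxter equation, the spin of the rows can be changed without changing the leading eigenvector of the transfer matrix. For each $-1<\Delta<1$ we find a spin at which the heights have convex pair interactions, and we carry strict convexity back to the six vertex model through the common eigenvector.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

The height function of the six vertex model in a large domain is expected to concentrate around a deterministic limit shape. The variational description of this shape was proposed in \cite{ZJ02}, \cite{PR10}, by analogy with the theorem of Cohn, Kenyon and Propp for domino tilings \cite{CKP01}. The height function does concentrate on the set of minimizers of a surface tension functional. To get a single limit shape from this, one needs the surface tension to be \emph{strictly} convex.

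The Bethe ansatz predicts strict convexity whenever
\begin{equation*}
\Delta=\frac{a^2+b^2-c^2}{2ab}<1
\end{equation*}
(see \cite{SYY67}, \cite{Nol92}, \cite{PR10}). Lammers and Tassy \cite{LT24} proved it for $c\ge\max(a,b)$. Their argument needs the model to be monotone in the boundary conditions, and this fails for $c<\max(a,b)$. The remaining region $|a-b|<c<\max(a,b)$ contains all weights with $\frac12<\Delta<1$, for example $a=b=1$, $0<c<1$. To our knowledge, strict convexity has been open there.

In this paper we prove the prediction in full. The main points are the following.
\begin{itemize}
\item For every $-1<\Delta<1$ we exhibit a height model with convex pair interactions whose transfer matrix has the same leading eigenvector as the six vertex transfer matrix. Its rows carry higher spin weights, and the spin grows to infinity as $\Delta\to1$.
\item We show that an affine piece of the six vertex surface tension would be visible in this eigenvector, and that the higher spin model rules it out.
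\item We deduce the absence of first order transitions in the external fields, the existence of ergodic Gibbs measures of all interior slopes, and the limit shape theorem.
\end{itemize}

\subsection{Surface tension and limit shapes}
\label{sub:intro_results}

We encode a six vertex configuration by a function $h\colon\Z^2\to\Z$ whose increments to the right and upwards are $0$ or $1$. Each unit square, or \emph{face}, corresponds to one vertex of the model. If the increments along its bottom, top, left and right sides are $(\eta,\eta';g,g')$, then its weight is
\begin{equation}
\label{eq:6v}
\begin{aligned}
a&\quad\text{for }(0,0;0,0),\ (1,1;1,1),\\
b&\quad\text{for }(1,1;0,0),\ (0,0;1,1),\\
c&\quad\text{for }(0,1;0,1),\ (1,0;1,0).
\end{aligned}
\end{equation}
For $u\in(0,1)^2$, let $Z_N(u)$ be the total weight of the height functions on $\{0,\ldots,N\}^2$ which equal $\lfloor u\cdot p\rfloor$ at all boundary points $p$. The \emph{surface tension} is
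\begin{equation}
\label{eq:pinned}
\sigma(u)=-\lim_{N\to\infty}N^{-2}\log Z_N(u).
\end{equation}

\begin{theorem}[Theorem \ref{thm:main} in the text]
\label{thm:intro_main}
Let $a,b,c>0$ and $\Delta<1$. Then $\sigma$ is strictly convex on $(0,1)^2$.
\end{theorem}

The condition $\Delta<1$ cannot be weakened. For $\Delta\ge1$ suitable external fields make the weights stochastic, and a continuum of slopes coexist at these fields; see \cite{BS95}, \cite{Agg22}.

\begin{theorem}[Corollary \ref{cor:C1} and Theorem \ref{thm:limit_shape} in the text]
Let $a,b,c>0$ and $\Delta<1$.
\begin{enumerate}[label=\bf{\arabic*.}]
\item The free energy is a $C^1$ function of the two external fields on all of $\R^2$.
\item For every $u\in(0,1)^2$ there is a translation invariant ergodic Gibbs measure of slope $u$.
\item Take a bounded domain with piecewise smooth boundary, and boundary data which have an extension with gradient in $(0,1)^2$ almost everywhere in the domain. Then the rescaled height function converges in probability to the unique minimizer of $\int\sigma(\nabla\phi)$.
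\end{enumerate}
\end{theorem}

We do not obtain a formula for $\sigma$, and we do not address the uniqueness of the Gibbs measure with a given slope.

\subsection{Changing the spin of a row}

Our starting point is the work of Bufetov, Mucciconi and Petrov \cite{BMP21}, which develops the Yang-Baxter fields of \cite{BP19}. These random fields are built by dragging a cross vertex through a lattice of higher spin vertices. The spin Hall-Littlewood field depends on the spin parameter of this lattice. Its scalar marginal is the stochastic six vertex model, which does \emph{not} depend on the spin. Thus the spin may be chosen freely, and one can look for a value at which the whole field has better properties than its marginal.

We use this freedom in equilibrium. We take the same higher spin weights, with the quantization parameter on the unit circle. Dragging the cross around a cylinder shows that the distribution of a single row depends neither on the spin nor on the spectral parameter. (We need only the summed and infinitesimal form of this operation, and not the individual Markov moves.) Write $\Delta=\cos\gamma$. Rows of spin $J/2$ can have positive weights as long as $J\gamma<\pi$. We observe that at the \emph{largest} such $J$ the heights have convex pair interactions, so the monotonicity missing from the six vertex model is restored.

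It remains to return to spin $\frac12$. The two models have different surface tensions and share only an eigenvector. In the higher spin model, this eigenvector is smaller than its maximum by a factor $e^{-\mathrm{const}\cdot N^2}$ at every macroscopically non-flat row of length $N$. If the six vertex surface tension were affine on a segment, a zigzag row could be flattened at an arbitrarily small cost on the scale $N^2$. This gives a contradiction.

\subsection{Earlier work}

For $\Delta=0$ the surface tension is known explicitly from the dimer model \cite{CKP01}, \cite{KOS06}. Sheffield \cite{She05} proved strict convexity for convex nearest neighbor potentials, and Lammers and Tassy \cite{LT24} proved it for a wide class of monotone Lipschitz models. Section \ref{sec:log_concave} adapts Sheffield's cluster swapping argument, and we claim no novelty for the method of that section. The Bethe ansatz for the free energy was made rigorous in \cite{DKKMT22} in the absence of a field on the horizontal edges. Exchanges of rows with different spectral parameters are central to \cite{DKKMO20}.

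Among recent results, \cite{DKLM26} proves convergence to the Gaussian free field at zero slope for $-1\le\Delta\le-\frac12$. For domain wall boundary conditions, limit shapes are studied in \cite{Buf26}, \cite{BO26}, and the arctic boundary for $a,b\le c$ in \cite{Arc26}.

The higher spin weights come from the fusion procedure \cite{KRS81}. The use of a local commutation relation with a spin chain Hamiltonian goes back to Sutherland \cite{Sut70}.

\subsection{Notation}

Slopes are written as $u=(s,t)$, and the dual variables, called \emph{fields}, as $(V,H)$. The subdifferential of a convex function $f$ is $\partial f$. A positive sequence $w$ on an interval of integers is \emph{log-concave} if $w(m)^2\ge w(m-1)w(m+1)$ at all interior points.

\subsection{Outline}

In Section \ref{sec:models} we set up a class of height models and prove two estimates on the cylinder. In Section \ref{sec:higher_spin} we introduce the higher spin rows and their common eigenvector. In Section \ref{sec:log_concave} we treat log-concave models. Theorem \ref{thm:intro_main} is proved in Section \ref{sec:transfer}, and its consequences in Section \ref{sec:limit_shapes}. Appendix \ref{app:YBE} verifies the Yang-Baxter relation.

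\section{Height models and their free energy}
\label{sec:models}

The statements of this section hold for arbitrary positive weights. Later we apply them both to the six vertex model and to its higher spin companion.

\subsection{Height models}

Fix $J\in\Z_{\ge1}$. A \emph{height function} is a function $h\colon\Z^2\to\Z$ with
\begin{equation*}
h(x+1,y)-h(x,y)\in\{0,1\},\qquad h(x,y+1)-h(x,y)\in\{0,1,\ldots,J\}.
\end{equation*}
The increments around a face satisfy $\eta+g'=g+\eta'$. A \emph{height model of range $J$} assigns a positive weight $W(\eta,\eta';g,g')$ to each possible face. Set $R=[0,1]\times[0,J]$, and let $U$ be the interior of $R$. The six vertex model \eqref{eq:6v} has range $1$.

An integer valued function is a height function if and only if
\begin{equation}
\label{eq:lip}
h(q)-h(p)\le d(p,q):=(q_1-p_1)^++J(q_2-p_2)^+\qquad\text{for all }p,q.
\end{equation}
A function satisfying \eqref{eq:lip} on a subset of $\Z^2$ extends to a height function by the formula $q\mapsto\min_p\,(h(p)+d(p,q))$. Maxima and minima of height functions are height functions.

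Let $\mathcal Z_{L,M}(V,H)$ be the sum of $\prod_{\text{faces}}We^{V\eta+Hg}$ over all height functions, modulo constants, on a rectangle of $L\times M$ faces. It is submultiplicative under cutting the rectangle, so the \emph{free energy}
\begin{equation*}
f(V,H)=\lim_{N\to\infty}N^{-2}\log\mathcal Z_{N,N}(V,H)
\end{equation*}
exists. Covering a rectangle by large fixed squares, we get
\begin{equation}
\label{eq:rectangle}
\log\mathcal Z_{L,M}(V,H)\le LMf(V,H)+o(N^2)\qquad\text{uniformly in }L,M=O(N).
\end{equation}

\subsection{Equilibrium states}

Gradients of height functions form a subshift of finite type. A translation invariant probability measure $\mu$ on it has \emph{slope} $(\mu(\eta),\mu(g))\in R$ and entropy per site $\ent(\mu)$. Define
\begin{equation*}
\sigma(u)=-\max\{\ent(\mu)+\mu(\log W)\colon\mu\text{ has slope }u\},\qquad u\in R.
\end{equation*}
This function is bounded, convex and lower semicontinuous on $R$. We set $\sigma=+\infty$ outside $R$. An \emph{equilibrium state} at $(V,H)$ is a measure maximizing $\ent(\mu)+\mu(\log W+V\eta+Hg)$. We use the following standard facts, none of which requires monotonicity.

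\begin{enumerate}[label=\bf{(F\arabic*)}]
\item\label{F:dual} (Variational principle, \cite{Rue04}.) The maximum in the definition of an equilibrium state equals $f(V,H)$. Hence $f$ and $\sigma$ are Legendre transforms of each other, and $\partial f(V,H)$ is the set of slopes of equilibrium states. Almost all ergodic components of an equilibrium state are equilibrium states, so every extreme point of $\partial f(V,H)$ is the slope of an ergodic one.
\item\label{F:LR} (Lanford--Ruelle theorem, \cite{Rue04}.) On any subshift of finite type with a finite range potential, equilibrium states are Gibbs measures. In particular, suppose that every configuration in an event $E$ can be changed inside a fixed finite box into an admissible configuration in an event $E'$. If $E$ has positive probability, then so does $E'$.
\item\label{F:slope} Under a translation invariant measure on bounded gradients, almost surely $h(p)-h(0)=v\cdot p+o(|p|)$ for a random vector $v$. If the measure is ergodic, then $v$ is its slope. (The rescaled functions are uniformly Lipschitz, and their gradients converge weakly by the ergodic theorem.)
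\item\label{F:pinned} (\cite{LT24}; see also \cite{CKP01}, \cite{She05}.) For $u\in U$ the limit \eqref{eq:pinned} exists and equals $\sigma(u)$.
\end{enumerate}

\subsection{Slopes on the boundary}

\begin{lemma}
\label{lem:sides}
For any $(V,H)$ and $0<s<1$, neither $(s,0)$ nor $(s,J)$ belongs to $\partial f(V,H)$.
\end{lemma}

\begin{proof}
The map $h(x,y)\mapsto h(x,-y)+Jy$ turns the model into another height model and exchanges the two cases, so we consider $(s,0)$. Under a measure of this slope all rows coincide, and the entropy vanishes. If it is an equilibrium state, then $f(V,H)$ equals
\begin{equation*}
f_0:=(1-s)\log W(0,0;0,0)+s\log W(1,1;0,0)+Vs.
\end{equation*}
Let $\varkappa=\frac12\min(s,1-s)$, and take a large integer $L$. For arbitrary integers $0\le\omega_{x,m}\le\varkappa L$ put
\begin{equation*}
y_{x,m}=\lfloor L(m-sx)\rfloor+\omega_{x,m},\qquad h(x,y)=\max\{m\colon y_{x,m}\le y\}.
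\end{equation*}
Since $y_{x+1,m}<y_{x,m}<y_{x+1,m+1}$, this is a height function, and $h(x,y)=sx+y/L+O(1)$. On an $N\times N$ square we obtain at least $(\varkappa L)^{N^2/L-O(N)}$ different gradients. In each of them at most $2N^2/L+O(N)$ faces have $(g,g')\ne(0,0)$, so its weight is at least $\exp\bigl(N^2(f_0-C/L)-O(N)\bigr)$ with $C$ independent of $L$. Therefore $f(V,H)\ge f_0+(\log(\varkappa L)-C)/L$. This exceeds $f_0$ for large $L$, a contradiction.
\end{proof}

\subsection{Estimates on the cylinder}
\label{sub:cylinder}

Fix $0<s<1$, and let $n=\lfloor sN\rfloor$ with $N$ large. A \emph{row} is a function $h\colon\Z\to\Z$ with increments in $\{0,1\}$ and $h(x+N)=h(x)+n$. Denote $|h|=h(0)+\ldots+h(N-1)$. The \emph{transfer matrix} $T(h,h')$ is the product of the weights of $N$ consecutive faces between a lower row $h$ and an upper row $h'$. It is zero unless $0\le h'-h\le J$.

\begin{lemma}
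\label{lem:lower}
Let $\phi$ be a continuous piecewise affine function on $\R\times[0,A]$ with all gradients in $U$, with finitely many pieces per period, and with $\phi(x+1,y)=\phi(x,y)+s$. Let rows $h_N,h_N'$ satisfy $h_N(x)=N\phi(x/N,0)+o(N)$ and $h_N'(x)=N\phi(x/N,A)+o(N)$ uniformly in $0\le x\le N$. Then for $M=\lfloor AN\rfloor$,
\begin{equation*}
\log T^M(h_N,h_N')\ge-N^2\int_0^A\!\!\int_0^1\sigma(\nabla\phi)\,dx\,dy-o(N^2).
\end{equation*}
\end{lemma}

\begin{proof}
Choose finitely many disjoint closed squares in $(0,1)\times(0,A)$, each inside one affine piece, which leave out area at most $\varepsilon$. Dilate them by $N$. On the boundary of a square where $\nabla\phi=w$, prescribe a translate of $\lfloor w\cdot p\rfloor$ that is within $O(1)$ of $N\phi(p/N)$. Repeat these data periodically, adding $n$ per period, and prescribe $h_N,h_N'$ at heights $0$ and $M$.

The gradients of $\phi$ lie in a compact subset of $U$, so $\phi(q)-\phi(p)\le d(p,q)-c_0|q-p|$ for some $c_0>0$. Different parts of the data are at distance of order $N$ from each other. Hence the data satisfy \eqref{eq:lip} for large $N$, and the extension formula gives a periodic extension. Keep this extension outside the squares and fill the squares arbitrarily. The faces outside contribute at least $e^{-C\varepsilon N^2-o(N^2)}$, and the contribution of each square is given by \ref{F:pinned}. Now let $\varepsilon\to0$.
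\end{proof}

For a field $H$, denote
\begin{equation*}
\Sigma_M(h)=\sum_{h'}T^M(h,h')\,e^{H(|h'|-|h|)}.
\end{equation*}

\begin{lemma}
\label{lem:upper}
Fix $V,H,\tau\in\R$, and let $M=O(N)$. Uniformly over rows $h$ and integers $x\le x'\le x+N$,
\begin{align*}
\log\Sigma_M(h)\le{}& MN\bigl(f(V,H)-Vs\bigr)+M(x'-x)\bigl(f(V+\tau,H)-f(V,H)\bigr)\\
&-\tau M\bigl(h(x')-h(x)\bigr)+|\tau|JM^2+o(N^2).
\end{align*}
\end{lemma}

\begin{proof}
The quantity $\Sigma_M(h)$ is the sum of $\prod_{\text{faces}}We^{Hg}$ over the height functions on the cylinder with bottom row $h$. In every row the increments $\eta$ sum to $n$. Their sum between $x$ and $x'$ differs from $h(x')-h(x)$ by at most $JM$. So we may insert a factor $e^{V\eta}$ at every face, and a further factor $e^{\tau\eta}$ at every face between $x$ and $x'$, at the price of a factor at most $\exp\bigl(-VnM-\tau M(h(x')-h(x))+|\tau|JM^2\bigr)$. Cut the cylinder along the columns $x$ and $x'$, and apply \eqref{eq:rectangle} to the two rectangles.
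\end{proof}

\section{Higher spin rows}
\label{sec:higher_spin}

Throughout this section $\Delta=\cos\gamma$ with $0<\gamma<\pi$.

\subsection{The weights}

\begin{definition}
\label{def:weights}
Let $J\ge1$ and $\alpha>0$ satisfy $\alpha+J\gamma<\pi$. Put
\begin{equation*}
A_g=\sin\bigl(\alpha+(J-g)\gamma\bigr),\qquad B_g=\sin(\alpha+g\gamma),\qquad P_g=\sin\bigl((g+1)\gamma\bigr)\sin\bigl((J-g)\gamma\bigr).
\end{equation*}
The height model $W^{J,\alpha}$ of range $J$ has the face weights
\begin{gather*}
W(0,0;g,g)=A_g,\qquad W(1,1;g,g)=B_g,\\
W(0,1;g,g+1)=W(1,0;g+1,g)=\sqrt{P_g}.
\end{gather*}
\end{definition}

All these weights are positive. We will often use that
\begin{equation}
\label{eq:P}
2P_g=\cos\bigl((2g+1-J)\gamma\bigr)-\cos\bigl((J+1)\gamma\bigr),\qquad P_{-1}=P_J=0.
\end{equation}

\begin{example}
\label{ex:6v}
For $J=1$ we get the six vertex model with $(a,b,c)=(\sin(\alpha+\gamma),\sin\alpha,\sin\gamma)$. Positive weights with $|\Delta|<1$ are the sides of a triangle, and $\gamma$ is its angle opposite to $c$. So by the law of sines all such weights arise in this way, up to a common factor.
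\end{example}

\begin{remark}
The weights $w_{u,s}$ of \cite[Section 3.2]{BMP21}, introduced in \cite{Bor17}, are proportional to $1-suq^g$, $u-sq^g$, $u(1-s^2q^g)$ and $1-q^{g+1}$. (In this remark $u$ and $s$ are the spectral and spin parameters of these papers.) Substitute $q=e^{2\mathrm i\gamma}$, $s=e^{-\mathrm iJ\gamma}$ and $u=e^{-\mathrm i(2\alpha+J\gamma)}$. The absolute values of the first two weights become $2A_g$ and $2B_g$, and the product of the absolute values of the last two becomes $4P_g$.
\end{remark}

\subsection{The common eigenvector}

Write $W(\eta,\eta';g)$ for the weight of the face with $g'=g+\eta'-\eta$. We set it to zero if $g$ or $g'$ lies outside $\{0,\ldots,J\}$. Let $\dot W=\partial W/\partial\alpha$. For fixed $g$ and $X,Y\in\{W,\dot W\}$, two adjacent faces define the $4\times4$ matrix
\begin{equation*}
(X*Y)(\eta_1\eta_2,\eta_1'\eta_2')=X(\eta_1,\eta_1';g)\,Y(\eta_2,\eta_2';g+\eta_1'-\eta_1).
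\end{equation*}
Let $\mathsf r$ be the $4\times4$ matrix whose only nonzero entries are
\begin{equation*}
\mathsf r(10,01)=\mathsf r(01,10)=1,\qquad\mathsf r(10,10)=\mathsf r(01,01)=-\Delta.
\end{equation*}
It is the first order term of the cross vertex between two columns with close spectral parameters, and it does not depend on $J$ or $\alpha$. To first order, the Yang-Baxter equation reads as follows.

\begin{proposition}
\label{prop:YBE}
For the weights $W^{J,\alpha}$ we have
\begin{equation}
\label{eq:YBE}
\mathsf r\,(W*W)-(W*W)\,\mathsf r=\sin\gamma\,\bigl(\dot W*W-W*\dot W\bigr).
\end{equation}
\end{proposition}

This known relation is checked in Appendix \ref{app:YBE}. Let $N$ and $n$ be as in Section \ref{sub:cylinder}, and let $T_{J,\alpha}$ be the transfer matrix of $W^{J,\alpha}$.

\begin{proposition}
\label{prop:eigenvector}
For each $H\in\R$ there is a positive function $\psi$ on rows, with $\psi(h+1)=\psi(h)$, such that for all $(J,\alpha)$ as in Definition \ref{def:weights}
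\begin{equation}
\label{eq:eigen}
\sum_{h'}T_{J,\alpha}(h,h')\,e^{H(|h'|-|h|)}\,\psi(h')=\Lambda_{J,\alpha}\,\psi(h)
\end{equation}
with some $\Lambda_{J,\alpha}>0$. The function $\psi$ depends only on $N,n,H$ and $\Delta$.
\end{proposition}

\begin{proof}
Let $\mathsf r_x$ be the matrix on rows that acts by $\mathsf r$ on the two increments adjacent to $x$. Its off-diagonal entries change $h$ by $\pm1$ on the residue class of $x$ modulo $N$. Put $\mathsf H=\sum_{x\bmod N}\mathsf r_x$. For two rows $h,h'$, let $W_x$ be the weight of the face between $x-1$ and $x$. By \eqref{eq:YBE},
\begin{equation*}
\bigl(\mathsf HT_{J,\alpha}-T_{J,\alpha}\mathsf H\bigr)(h,h')=\sin\gamma\sum_{x\bmod N}\bigl(\dot W_xW_{x+1}-W_x\dot W_{x+1}\bigr)\prod_{z\ne x,x+1}W_z=0,
\end{equation*}
because the sum telescopes.

Both matrices preserve the finite-dimensional space of functions $\Psi$ with $\Psi(h+1)=e^{HN}\Psi(h)$. On this space $\mathsf H$ is irreducible and has nonnegative off-diagonal entries. By the Perron--Frobenius theorem it has a simple eigenvalue with a positive eigenvector $\Psi$. Every $T_{J,\alpha}$ commutes with $\mathsf H$, so it multiplies $\Psi$ by a positive number. Take $\psi(h)=e^{-H|h|}\Psi(h)$.
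\end{proof}

The same argument applies to left eigenvectors. So on an infinitely long cylinder, all the models $W^{J,\alpha}$ induce the same distribution on the increments of one row.

\subsection{A log-concave member of the family}

\begin{definition}
\label{def:log_concave}
A height model is \emph{log-concave} if
\begin{equation*}
W(\eta,\eta';g,g')=\sqrt{\Phi(g)\Phi(g')}\;\chi_+(g+\eta')\,\chi_-(g-\eta)
\end{equation*}
for positive log-concave sequences $\Phi$ on $\{0,\ldots,J\}$, $\chi_+$ on $\{0,\ldots,J+1\}$, and $\chi_-$ on $\{-1,\ldots,J\}$.
\end{definition}

The arguments of $\chi_+$ and $\chi_-$ are the increments of $h$ along the two diagonals of the face.

\begin{example}
\label{ex:FKG}
The six vertex model has this form with $\Phi\equiv1$, $\chi_+=(a,c,a)$ and $\chi_-=(b/c,1,b/c)$. These sequences are log-concave exactly when $c\ge\max(a,b)$.
\end{example}

\begin{proposition}
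\label{prop:log_concave}
Let $J\ge1$ be the integer with $J\gamma<\pi\le(J+1)\gamma$, and let $\alpha=(\pi-J\gamma)/2$. Then the model $W^{J,\alpha}$ is log-concave.
\end{proposition}

\begin{proof}
For this $\alpha$ we have $A_g=B_g=\cos\bigl((g-J/2)\gamma\bigr)$. We need two inequalities. First, by \eqref{eq:P},
\begin{equation}
\label{eq:ineq1}
P_g-A_gA_{g+1}=-\frac{\cos((J+1)\gamma)+\cos\gamma}{2}=-\cos\frac{(J+2)\gamma}{2}\,\cos\frac{J\gamma}{2}>0,
\end{equation}
since $J\gamma<\pi<(J+2)\gamma<3\pi$. Second, apply $\sin x\sin y\le\sin^2\frac{x+y}2$ twice. For $1\le g\le J-1$ this gives
\begin{equation}
\label{eq:ineq2}
\begin{split}
\sqrt{P_{g-1}P_g}&\le\sin\bigl((g+\tfrac12)\gamma\bigr)\sin\bigl((J-g+\tfrac12)\gamma\bigr)\\
&=\frac{\cos((2g-J)\gamma)-\cos((J+1)\gamma)}{2}\le\frac{\cos((2g-J)\gamma)+1}{2}=A_g^2.
\end{split}
\end{equation}

Define $\chi$ on $\{0,\ldots,J+1\}$ and $\Phi$ on $\{0,\ldots,J\}$ by
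\begin{equation*}
\chi(0)=\chi(1)=1,\qquad\frac{\chi(g+1)^2}{\chi(g)\chi(g+2)}=\frac{P_g}{A_gA_{g+1}},\qquad\Phi(g)=\frac{A_g}{\chi(g)\chi(g+1)},
\end{equation*}
and set $\chi_+(m)=\chi(m)$, $\chi_-(m)=\chi(m+1)$. For a face with $g'=g$, the product in Definition \ref{def:log_concave} is $\Phi(g)\chi(g)\chi(g+1)=A_g$. For a face with vertical increments $g$ and $g+1$, in either order, it is $\sqrt{\Phi(g)\Phi(g+1)}\,\chi(g+1)^2=\sqrt{P_g}$. The sequence $\chi$ is log-concave by \eqref{eq:ineq1}. Finally,
\begin{equation*}
\frac{\Phi(g)^2}{\Phi(g-1)\Phi(g+1)}=\frac{A_g^2}{A_{g-1}A_{g+1}}\cdot\frac{A_{g-1}A_g}{P_{g-1}}\cdot\frac{A_gA_{g+1}}{P_g}=\frac{A_g^4}{P_{g-1}P_g}\ge1
\end{equation*}
by \eqref{eq:ineq2}.
\end{proof}

\section{Log-concave models}
\label{sec:log_concave}

In this section we show that a log-concave model has no coexistence of slopes. The result is of the type proved in \cite{She05} and \cite{LT24}. Since our interactions include the diagonals, we give a complete proof, following the cluster swapping method of \cite{She05}.

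\begin{theorem}
\label{thm:log_concave}
For a log-concave model, if $\partial f(V,H)$ meets $U$, then it consists of one point.
\end{theorem}

Let $G$ be the graph on $\Z^2$ with edges in the directions $(1,0),(0,1),(1,1),(-1,1)$. Connectivity refers to $G$ throughout the section. Set $k=J+1$. We begin with a topological lemma.

\begin{lemma}
\label{lem:band}
Let $D\colon\Z^2\to\Z$ change by at most $k$ along each edge of $G$. Suppose that $D\ge m$ on some infinite connected set and $D\le m$ on some infinite connected set. Then $\{|D-m|\le k\}$ has an infinite component.
\end{lemma}

\begin{proof}
If all components are finite, then every finite box is surrounded by a nearest neighbor circuit on which $|D-m|>k$. The sign of $D-m$ is constant along this circuit. But for a large box the circuit meets both infinite sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log_concave}]
\textbf{Step 1. Two states.}
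Assume that $\partial f(V,H)$ meets $U$ and is not a point. If points of a rectangle lie pairwise on common sides, then they all lie on one side. So $\partial f(V,H)$ has two distinct extreme points $u_1,u_2$ with $u=(u_1+u_2)/2\in U$. By \ref{F:dual} they are the slopes of ergodic equilibrium states $\mu_1,\mu_2$.

\medskip\noindent\textbf{Step 2. The doubled model.}
Up to boundary factors, the weight of $h$ with the fields included is $\prod_{e\in G}w_e(\nabla_eh)$. In the four directions of $G$, the factor $w_e(m)$ equals $e^{Vm}$, $e^{Hm}\Phi(m)$, $\chi_+(m)$ and $\chi_-(m)$, and it is zero outside the allowed range of $m$. Each $w_e$ is log-concave on its support, which is an interval of length at most $k$.

For two height functions put $S=h_1+h_2$ and $D=h_1-h_2$. An edge contributes $\omega_e(\nabla_eS,\nabla_eD)$, where
\begin{equation*}
\omega_e(m,j)=w_e\Bigl(\frac{m+j}2\Bigr)w_e\Bigl(\frac{m-j}2\Bigr),\qquad j\equiv m\pmod2.
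\end{equation*}
This is even in $j$, nonincreasing in $|j|$ by log-concavity, and zero for $|j|>k$. Hence
\begin{equation}
\label{eq:layers}
\omega_e(m,j)=\sum_{r\ge|j|,\ r\equiv m\ (\mathrm{mod}\ 2)}\pi_e(m,r),\qquad\pi_e(m,r):=\omega_e(m,r)-\omega_e(m,r+2)\ge0.
\end{equation}

An \emph{extended configuration} consists of the gradient of an integer valued function $S$, numbers $r_e\in\{0,\ldots,k\}$, and a function $\theta\colon\Z^2\to\Z/16k\Z$. For every edge $e=(p,q)$ we require
\begin{equation*}
\theta(q)-\theta(p)\equiv\nabla_eS\equiv r_e\pmod2,\qquad\dist(\theta(p),\theta(q))\le r_e,\qquad\pi_e(\nabla_eS,r_e)>0.
\end{equation*}
Its weight is $\prod_e\pi_e(\nabla_eS,r_e)$. The cycles of $G$ are generated by triangles, and $3k<16k$. So $\theta$ lifts to a function $D\colon\Z^2\to\Z$ with $|\nabla_eD|\le r_e$, which is unique up to adding a multiple of $16k$. Then $(\nabla S\pm\nabla D)/2$ are the gradients of two height functions $h_1,h_2$. Thus an extended configuration is the same as a quadruple $(\nabla h_1,\nabla h_2,\theta(0),r)$.

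Extended configurations form a subshift of finite type. By \eqref{eq:layers} its free energy is $2f(V,H)$. Define a measure $\nu$ on it as follows. Sample $\nabla h_1,\nabla h_2$ independently from $\mu_1,\mu_2$, and $\theta(0)$ uniformly. Then sample the $r_e$ independently, with probabilities proportional to the terms of \eqref{eq:layers}. The entropy of $\nu$ plus its mean log-weight per site is $2f(V,H)$, so $\nu$ is an equilibrium state.

\medskip\noindent\textbf{Step 3. Swapping the infinite clusters.}
Call $e=(p,q)$ \emph{open} if $\dist(\theta(p),-\theta(q))>r_e$. Replacing $\theta$ by $-\theta$ on any union of open clusters gives an extended configuration with the same weight and the same open edges. The endpoints of an open edge either both have $\theta\in(0,8k)$ or both have $\theta\in(-8k,0)$. Accordingly, we call each infinite open cluster positive or negative.

Let $\tilde\nu$ be the image of $\nu$ under replacing $\theta$ by $-\theta$ on all negative infinite clusters. This measure is translation invariant and has the same mean log-weight as $\nu$. In a finite box, the changed vertices are exactly those joined by open edges inside the box to a changed boundary vertex. So the old configuration in the box is determined by the new one and one bit per boundary vertex. Hence $\ent(\tilde\nu)\ge\ent(\nu)$, and $\tilde\nu$ is an equilibrium state as well.

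\medskip\noindent\textbf{Step 4. Infinitely many infinite components.}
Consider the sets
\begin{equation*}
\mathcal B_i=\{|D-(8i+4)k|\le k\},\qquad\mathcal B=\bigcup_{i\in\Z}\mathcal B_i.
\end{equation*}
The set $\mathcal B$ is determined by $\theta$ and is not changed by the swap. Different sets $\mathcal B_i$ are not adjacent. Every edge inside $\mathcal B$ is open, since for such an edge $\dist(\theta(p),-\theta(q))\ge6k$. So an infinite component of $\mathcal B_i$ lies in an infinite open cluster, which is positive for even $i$ and negative for odd $i$.

If $D$ has a nonzero asymptotic slope, then it tends to $+\infty$ and to $-\infty$ along two opposite coordinate rays. By Lemma \ref{lem:band}, every $\mathcal B_i$ then has an infinite component. Under $\nu$ the asymptotic slope is $u_1-u_2\ne0$. Therefore $\mathcal B$ has infinitely many infinite components, both under $\nu$ and under $\tilde\nu$.

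Under $\tilde\nu$ no $\mathcal B_i$ with odd $i$ has an infinite component. This has two consequences. First, the asymptotic slope of $D$, which exists by \ref{F:slope}, is zero. Since $S$ has not changed, both $h_1$ and $h_2$ have asymptotic slope $u$. Second, all infinite components of $\mathcal B$ lie in a single $\mathcal B_i$, for otherwise Lemma \ref{lem:band} would give one with an odd index in between. We choose the lift $D$ so that $i=0$, and the additive constants so that $h_1(0)=0$ and $h_1-h_2=D-4k$. Then $\mathcal B_0=\{|h_1-h_2|\le k\}$.

\medskip\noindent\textbf{Step 5. A local modification.}
For some $L$, with positive $\tilde\nu$-probability the box $Q=[-L,L]^2$ meets three distinct infinite components of $\mathcal B$. Choose $\varepsilon>0$ with $u+[-\varepsilon,\varepsilon]^2\subset R$. Then
\begin{equation*}
h^\pm(p)=\bigl\lfloor u\cdot p\pm\varepsilon\,(\|p\|_\infty-L)^+\bigr\rfloor
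\end{equation*}
are height functions. Replace $h_j$ by $\min\bigl(h^+,\max(h^-,h_j)\bigr)$ for $j=1,2$. Since $h_j(p)=u\cdot p+o(|p|)$, this changes only finitely many values. After passing to a smaller event of positive probability, we may assume that all the changes lie in a fixed box $Q'\supset Q$. Update $\theta$ accordingly, and choose admissible $r_e$ on the affected edges.

The modification makes $h_1=h_2$ on $Q$, and it does not increase $|h_1-h_2|$ anywhere. So the new set $\mathcal B$ contains $Q$ and the three old components, and it agrees with the old set outside $Q'$. Hence it has a component which leaves at least three infinite pieces when $Q'$ is removed. By \ref{F:LR}, this event has positive $\tilde\nu$-probability. But in a translation invariant percolation on $G$, almost surely no component has more than two ends (\cite{BK89}, \cite{BLPS99}). This contradiction completes the proof.
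\end{proof}

\section{From higher spin back to the six vertex model}
\label{sec:transfer}

\subsection{The eigenvector is concentrated on flat rows}

Fix $\Delta\in(-1,1)$, $s\in(0,1)$ and $H\in\R$. Let $\psi$ be the eigenvector of Proposition \ref{prop:eigenvector} with $n=\lfloor sN\rfloor$. We call a row $h$ \emph{$\delta$-bent} if
\begin{equation*}
|h(x')-h(x)-s(x'-x)|\ge\delta N\qquad\text{for some }x\le x'\le x+N.
\end{equation*}

\begin{proposition}
\label{prop:flat}
For every $\delta>0$ there is $c_\delta>0$ such that for all large $N$ and all $\delta$-bent rows $h$,
\begin{equation*}
\psi(h)\le e^{-c_\delta N^2}\max\psi.
\end{equation*}
\end{proposition}

\begin{proof}
In this proof $J,f,\sigma,T$ and $\Lambda$ refer to the log-concave model of Proposition \ref{prop:log_concave}.

The convex function $V\mapsto f(V,H)-Vs$ tends to $+\infty$ as $V\to\pm\infty$. Let $V$ be a point of minimum, and let $F$ be the minimal value. Then $(s,t)\in\partial f(V,H)$ for some $t$. By Lemma \ref{lem:sides} we have $(s,t)\in U$, and by Theorem \ref{thm:log_concave} the function $f$ is differentiable at $(V,H)$. So we can fix $\tau_0>0$ such that
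\begin{equation}
\label{eq:tau}
f(V+\tau,H)-f(V,H)-\tau s\le\delta\tau_0/4\qquad\text{for }\tau=\pm\tau_0.
\end{equation}

We first bound $\Lambda$ from below. Let $h_N(x)=\lfloor nx/N\rfloor$ and $h_N'=h_N+\lfloor tN\rfloor$. Iterating \eqref{eq:eigen} and keeping one term, we get $\Lambda^N\ge T^N(h_N,h_N')\,e^{HN\lfloor tN\rfloor}$. Lemma \ref{lem:lower} with $\phi=sx+ty$ gives
\begin{equation}
\label{eq:Lambda_lower}
\log\Lambda\ge N\bigl(Ht-\sigma(s,t)\bigr)-o(N)=NF-o(N).
\end{equation}

Now let $h$ be $\delta$-bent at $x,x'$. Take $M=\lfloor\delta N/(2J)\rfloor$, and choose $\tau=\pm\tau_0$ with the sign of $h(x')-h(x)-s(x'-x)$. By Lemma \ref{lem:upper} and \eqref{eq:tau},
\begin{equation*}
\log\Sigma_M(h)\le MNF+\delta\tau_0MN\bigl(\tfrac14-1+\tfrac12\bigr)+o(N^2).
\end{equation*}
By \eqref{eq:eigen} we have $\Lambda^M\psi(h)\le\Sigma_M(h)\max\psi$. Together with \eqref{eq:Lambda_lower}, this proves the claim for any $c_\delta<\delta^2\tau_0/(8J)$.
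\end{proof}

\subsection{Strict convexity}

From now on $f$ and $\sigma$ refer to the six vertex model, so that $U=(0,1)^2$.

\begin{theorem}
\label{thm:main}
If $a,b,c>0$ and $\Delta<1$, then $\sigma$ is strictly convex on $U$.
\end{theorem}

\begin{proof}
Suppose that $\sigma$ is affine on a segment $[u-v,u+v]\subset U$ with $v\ne0$. Write $u=(s,t)$ and $v=(v_1,v_2)$. For any $(V,H)\in\partial\sigma(u)$, the convex function
\begin{equation*}
\mathcal E(w)=\sigma(w)+f(V,H)-Vw_1-Hw_2
\end{equation*}
is nonnegative and vanishes at $u$. So it vanishes on the whole segment, that is, the segment lies in $\partial f(V,H)$.

If $\Delta\le-1$, then $c\ge a+b$, and this contradicts Example \ref{ex:FKG} and Theorem \ref{thm:log_concave}. So let $|\Delta|<1$. By Example \ref{ex:6v} we may assume that the model is $W^{1,\alpha}$. Denote its transfer matrix by $T$ and its eigenvalue in \eqref{eq:eigen} by $\Lambda$. The weights \eqref{eq:6v} are invariant under exchanging the two coordinates, so we may also assume that $v_1>0$.

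\medskip\noindent\textbf{Step 1. Choice of the fields.}
The function $\sigma$ might fail to be differentiable at $u$, so the choice of $(V,H)$ matters. In the compact set $\partial\sigma(u)$ we take a point with the \emph{largest} $H$. This $H$ equals the one-sided derivative of $\sigma$ at $u$ in the direction $(0,1)$. Therefore
\begin{equation}
\label{eq:one_sided}
\mathcal E(s,t+\varepsilon)=o(\varepsilon)\qquad\text{as }\varepsilon\downarrow0.
\end{equation}
Let $\psi$ be the eigenvector corresponding to these $s$ and $H$, and put $F=f(V,H)-Vs$.

\medskip\noindent\textbf{Step 2. Flattening a zigzag.}
For small $\varepsilon>0$ put $A=v_1/(2\varepsilon)$ and
\begin{equation*}
\phi(x,y)=sx+ty+\max\Bigl\{v_1\dist\Bigl(x+\frac{v_2}{v_1}\,y,\ \Z\Bigr),\ \varepsilon y\Bigr\},\qquad0\le y\le A.
\end{equation*}
The gradient of $\phi$ takes only the values $u+v$, $u-v$ and $(s,t+\varepsilon)$. Hence, by \eqref{eq:one_sided},
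\begin{equation}
\label{eq:cheap}
I_\varepsilon:=\int_0^A\!\!\int_0^1\mathcal E(\nabla\phi)\,dx\,dy\le\frac{v_1}{2\varepsilon}\,\mathcal E(s,t+\varepsilon)\longrightarrow0\qquad\text{as }\varepsilon\downarrow0.
\end{equation}
The top profile $\phi(\cdot,A)$ is affine with slope $s$. The bottom profile $\phi(x,0)=sx+v_1\dist(x,\Z)$ is a zigzag which does not depend on $\varepsilon$. For large $N$, the function
\begin{equation*}
h_N(x)=\bigl\lfloor nx/N+Nv_1\dist(x/N,\Z)\bigr\rfloor
\end{equation*}
is a row, and it is $\delta$-bent with $\delta=v_1/4$.

\medskip\noindent\textbf{Step 3. The two estimates on $\psi$.}
Let $h_N'$ be a row at which $\psi$ is maximal. By Proposition \ref{prop:flat}, for every $\delta'>0$ this row is not $\delta'$-bent once $N$ is large. After adding an integer constant, we thus have $h_N'(x)=N\phi(x/N,A)+o(N)$ uniformly in $0\le x\le N$.

Fix $\varepsilon$, and let $M=\lfloor AN\rfloor$. By \eqref{eq:eigen},
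\begin{equation}
\label{eq:one_term}
\Lambda^M\psi(h_N)\ge T^M(h_N,h_N')\,e^{H(|h_N'|-|h_N|)}\max\psi.
\end{equation}
Apply Lemma \ref{lem:lower}, and note that $|h_N'|-|h_N|=N^2\iint\partial_y\phi+o(N^2)$. The logarithm of the factor in front of $\max\psi$ in \eqref{eq:one_term} is then at least
\begin{equation*}
N^2\int_0^A\!\!\int_0^1\bigl(H\,\partial_y\phi-\sigma(\nabla\phi)\bigr)\,dx\,dy-o(N^2)=N^2(AF-I_\varepsilon)-o(N^2).
\end{equation*}
Here we used that $\int_0^1\partial_x\phi\,dx=s$ for each $y$. On the other hand, \eqref{eq:eigen} at the row $h_N'$ gives $\Lambda^M\le\Sigma_M(h_N')$. By Lemma \ref{lem:upper} with $\tau=0$, this is at most $\exp\bigl(N^2AF+o(N^2)\bigr)$. We conclude that
\begin{equation*}
\psi(h_N)\ge e^{-I_\varepsilon N^2-o(N^2)}\max\psi.
\end{equation*}
But Proposition \ref{prop:flat} gives $\psi(h_N)\le e^{-c_\delta N^2}\max\psi$, where $\delta=v_1/4$ and $c_\delta$ do not depend on $\varepsilon$. So $I_\varepsilon\ge c_\delta$ for all small $\varepsilon$, which contradicts \eqref{eq:cheap}.
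\end{proof}

\section{Gibbs measures and limit shapes}
\label{sec:limit_shapes}

In this section $a,b,c>0$ and $\Delta<1$. By an \emph{open side} we mean a side of the square $R=[0,1]^2$ without its endpoints. By Lemma \ref{lem:sides} and the symmetry between the coordinates,
\begin{equation}
\label{eq:no_subgradient}
\partial\sigma(w)=\varnothing\qquad\text{for every $w$ in an open side.}
\end{equation}

\subsection{Gibbs measures}

\begin{corollary}
\label{cor:C1}
The free energy $f$ is continuously differentiable on $\R^2$. For every $u\in U$ the six vertex model has a translation invariant ergodic Gibbs measure of slope $u$.
\end{corollary}

\begin{proof}
Suppose that $\partial f(V,H)$ contains two points. Then $\sigma$ is affine on the segment between them. Its midpoint cannot lie in $U$ by Theorem \ref{thm:main}, and it cannot lie in an open side by \eqref{eq:no_subgradient}. So $\partial f(V,H)$ is always a single point, and the convex function $f$ is $C^1$.

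Given $u\in U$, take $(V,H)\in\partial\sigma(u)$. Then $\partial f(V,H)=\{u\}$. By \ref{F:dual} and \ref{F:LR} there is an ergodic Gibbs measure of slope $u$ for the model with these fields. The fields do not affect conditional distributions in finite regions, since the sums of $\eta$ and of $g$ over a box are fixed by the heights on its boundary.
\end{proof}

\subsection{Limit shapes}

Let $\Omega\subset\R^2$ be a bounded open set with piecewise smooth boundary. Let $\phi_0$ be a Lipschitz function on $\R^2$ with $\nabla\phi_0\in R$ almost everywhere, and with $\nabla\phi_0\in U$ almost everywhere in $\Omega$. For example, domain wall boundary conditions correspond to $\Omega=(0,1)^2$ and $\phi_0=xy$ on $\Omega$. Denote by $\mathcal A$ the set of Lipschitz functions with gradient in $R$ which equal $\phi_0$ outside $\Omega$. The lower semicontinuous functional
\begin{equation*}
\mathcal I(\phi)=\int_\Omega\sigma(\nabla\phi)
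\end{equation*}
attains its minimum on the compact convex set $\mathcal A$.

Let $h_N^0$ be height functions with $N^{-1}h_N^0(\lfloor N\,\cdot\,\rfloor)\to\phi_0$ locally uniformly. Sample $h_N$ among the height functions equal to $h_N^0$ outside $N\Omega$, with probability proportional to the product of the weights of the faces that meet $N\Omega$. We use the large deviation principle of \cite{LT24}, which does not assume monotonicity. It implies that for every $\varepsilon>0$, with probability $1-e^{-\mathrm{const}\cdot N^2}$ the function $N^{-1}h_N(\lfloor N\,\cdot\,\rfloor)$ is within $\varepsilon$ of some minimizer of $\mathcal I$, uniformly on $\Omega$.

\begin{theorem}
\label{thm:limit_shape}
The functional $\mathcal I$ has a unique minimizer $\phi^*$ in $\mathcal A$. Consequently, $N^{-1}h_N(\lfloor N\,\cdot\,\rfloor)$ converges to $\phi^*$ uniformly on $\Omega$, in probability.
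\end{theorem}

\begin{proof}
Let $\phi$ be a minimizer. We claim that the set of points of $\Omega$ at which $\nabla\phi$ lies in an open side has measure zero. The quotients
\begin{equation*}
\varepsilon^{-1}\Bigl(\sigma\bigl((1-\varepsilon)\nabla\phi+\varepsilon\nabla\phi_0\bigr)-\sigma(\nabla\phi)\Bigr)
\end{equation*}
are bounded above and decrease as $\varepsilon\downarrow0$. If a convex function is finite but has no subgradient at a point, then its derivative from this point towards any interior point of its domain is $-\infty$ \cite[Theorem 23.3]{Roc70}. So by \eqref{eq:no_subgradient} the quotients tend to $-\infty$ almost everywhere on the set in question. Their integrals over $\Omega$ are nonnegative because $\phi$ is a minimizer. The claim follows by monotone convergence.

Now let $\phi_1,\phi_2$ be two minimizers. Their average $\bar\phi$ is a minimizer too, and $\sigma$ is affine on the segment $[\nabla\phi_1,\nabla\phi_2]$ almost everywhere. Where the two gradients differ, Theorem \ref{thm:main} forces $\nabla\bar\phi$ to lie in an open side. By the claim, this happens on a null set. Hence $\phi_1=\phi_2$.
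\end{proof}

\appendix
\section{The Yang-Baxter relation}
\label{app:YBE}

Here we prove Proposition \ref{prop:YBE} by comparing the entries of the two sides of \eqref{eq:YBE}. An entry is indexed by the bottom increments $\eta_1\eta_2$ and the top increments $\eta_1'\eta_2'$. The matrix $\mathsf r$ preserves the sum of the two increments. So all terms of one entry have the same leftmost and rightmost vertical increments. We may assume that both lie in $\{0,\ldots,J\}$, since otherwise all terms vanish. Note that $P_g$ does not depend on $\alpha$.

\medskip\noindent\textbf{Case 1. Both indices lie in $\{00,11\}$.}
The left-hand side is zero. The right-hand side is zero as well, because either the two faces have the same weight or neither weight depends on $\alpha$.

\medskip\noindent\textbf{Case 2. Exactly one index lies in $\{10,01\}$.}
The outer vertical increments are $m$ and $m+1$ in some order, and every term contains one factor $\sqrt{P_m}$. After dividing by it we get the following table.
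\begin{equation*}
\begin{array}{c|c|c}
\text{entry}&\text{left-hand side}&\dot W*W-W*\dot W\\ \hline
(00,10)&\Delta A_{m+1}-A_m&-\dot A_{m+1}\rule{0pt}{13pt}\\
(00,01)&\Delta A_m-A_{m+1}&\dot A_m\\
(10,00)&A_{m+1}-\Delta A_m&-\dot A_m\\
(01,00)&A_m-\Delta A_{m+1}&\dot A_{m+1}\\
(11,10)&\Delta B_{m+1}-B_m&\dot B_{m+1}\\
(11,01)&\Delta B_m-B_{m+1}&-\dot B_m\\
(10,11)&B_{m+1}-\Delta B_m&\dot B_m\\
(01,11)&B_m-\Delta B_{m+1}&-\dot B_{m+1}
\end{array}
\end{equation*}
In each line the second column is $\sin\gamma$ times the third, by the addition formulas
\begin{equation*}
A_{g\mp1}=\Delta A_g\pm\sin\gamma\,\dot A_g,\qquad B_{g\pm1}=\Delta B_g\pm\sin\gamma\,\dot B_g.
\end{equation*}

\medskip\noindent\textbf{Case 3. Both indices lie in $\{10,01\}$.}
Both outer vertical increments equal $g$. In the basis $(10,01)$,
\begin{equation*}
W*W=\begin{pmatrix}A_gB_g&P_{g-1}\\P_g&A_gB_g\end{pmatrix}.
\end{equation*}
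This is also valid for $g=0$ and $g=J$, because $P_{-1}=P_J=0$. The two sides of \eqref{eq:YBE} are
\begin{equation*}
(P_g-P_{g-1})\begin{pmatrix}1&0\\0&-1\end{pmatrix}\qquad\text{and}\qquad\sin\gamma\,\bigl(\dot B_gA_g-B_g\dot A_g\bigr)\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation*}
By \eqref{eq:P} and Definition \ref{def:weights}, both coefficients equal $\sin\gamma\,\sin\bigl((J-2g)\gamma\bigr)$. This proves \eqref{eq:YBE}.

\end{document}
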